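\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\Diff}{\operatorname{Diff}({\mathbb C},0)}
\newcommand{\dbar}{\bar\partial}

\title[Foliations with Prescribed Space of Leaves]{Codimension One Singular Foliations with Prescribed Separatrices and Space of Leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In dimension two, a germ of foliation can be built from its separatrices and its holonomy. We prove an existence and uniqueness theorem of this kind for generalized hypersurfaces in any dimension. It yields germs in $(\C^3,0)$ whose transverse dynamics is non solvable at the origin and virtually cyclic at every other point. They are neither transversely projective nor pull-backs from a surface. We also prove that no leaf crosses a nodal separating block.
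\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We ask which ``spaces of leaves'' occur for germs of holomorphic codimension one foliations, and how much of the foliation they determine. We answer both questions, in any ambient dimension, for the \emph{GH-foliations} (generalized hypersurfaces), that is, the non dicritical germs without saddle nodes. The space of leaves is encoded by a \emph{transverse structure}, described below. The \emph{separatrix set} is the union of the invariant hypersurfaces. Our main result is the following.

\begin{theorem}\label{main}
Let $S$ be a germ of hypersurface in $(\C^n,0)$, $n\geq2$, and let $\pi:(M,D)\to(\C^n,S)$ be a reduction of its singularities.
\begin{enumerate}
\item Every transverse structure on $(M,D)$ is the transverse structure of a GH-foliation on $(\C^n,0)$ with separatrix set $S$.
\item Two GH-foliations with separatrix set $S$ and isomorphic transverse structures belong to an equisingular unfolding with constant separatrix set. In particular, their pull-backs to $M$ are conjugated by a transversely holomorphic $C^\infty$ diffeomorphism.
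\end{enumerate}
\end{theorem}

In dimension two, Lins Neto \cite{LN} constructed foliations with prescribed holonomy, and Genzmer \cite{Gen} showed that the analytic type of the separatrices can be prescribed too. Equisingular unfoldings are due to Mattei \cite{Mat}, and they are one of the tools in the topological classification of \cite{MMS}. The basic construction glues pieces of foliated surfaces and then contracts a compact curve. In higher dimension the gluings must satisfy conditions on triple overlaps, and the exceptional set is no longer compact. We know of no earlier existence theorem of this kind for an arbitrary hypersurface in dimension $n\geq3$.

A transverse structure is given as follows. Near each point of $K=\pi^{-1}(0)$ we choose a foliation having a simple singularity along $D$. These local foliations need not agree on the overlaps. We only identify their local leaf spaces, by a cocycle of maps that are tangent to the identity along $D$. The precise notion is Definition \ref{def:ts}. Every GH-foliation has such a structure, so Theorem \ref{main} says that there is no obstruction beyond the first order.

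For positive residues we get the following non linear Riemann--Hilbert theorem. Here $\mathbb B$ is a small ball and $f_1,\dots,f_r$ are equations of the components of $S$.

\begin{theorem}\label{mono}
Let $u=f_1^{\lambda_1}\cdots f_r^{\lambda_r}$ with $\lambda_j>0$, and let $\rho:\pi_1(\mathbb B\setminus S)\to\Diff$ be a representation whose linear part is the monodromy of $u$. Assume that the local fundamental group of $M\setminus D$ at each point of $K$ has linearizable image (for instance, finite image). Then there is a GH-foliation with separatrix set $S$ having a multivalued first integral $\tilde u=u\,(1+o(1))$ with monodromy $\rho$.
\end{theorem}

Malgrange's theorem \cite{Mal}, and the use of plane sections in \cite{CMR}, suggest that the transverse behavior of a germ is governed by its singularities in codimension two. Theorem \ref{main} produces germs for which this is not so.

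\begin{theorem}\label{exotic}
Let $G\subset\Diff$ be generated by involutions $\sigma_1,\dots,\sigma_m$ different from the identity, with $m\geq3$. There is a GH-foliation $\F$ on $(\C^3,0)$, with a multivalued first integral, such that:
\begin{enumerate}
\item The monodromy group of the first integral is $G$.
\item The singular locus is a union of lines $\Gamma_{ij}$. Near each point of $\Gamma_{ij}\setminus\{0\}$ the monodromy group is the virtually cyclic group $\langle\sigma_i,\sigma_j\rangle$.
\item If $G$ is not solvable, then $\F$ is not transversely projective, and it is not the pull-back of a foliation on a complex surface by a dominant meromorphic map.
\end{enumerate}
\end{theorem}

For instance, the involutions $-z$, $-z/(1+z)$ and $-z/(1+z^3)^{1/3}$ generate a non solvable group, and it is realized with separatrix set
$$
xyz(x+yz)(y+zx)(z+xy)=0.
$$
Cerveau, Lins Neto, Loray, Pereira and Touzet \cite{CLLPT} conjectured that a codimension one foliation on a projective manifold is transversely projective or a pull-back from a surface. A dichotomy of this type holds for the holonomy of a single quasi-projective leaf \cite{CLPT}. Theorem \ref{exotic} shows that the analogous statement for germs is false, already for GH-foliations. It says nothing about the global conjecture.

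Cano, Mattei and Ravara-Vago \cite{CMR} proved that the nodal separating blocks cut the exceptional divisor into pieces, each of which meets an invariant hypersurface. They left open whether a contracting ``secondary'' holonomy can carry leaves across a block in a foliation coming from $(\C^n,0)$. This is a first order question, and the answer is negative.

\begin{theorem}\label{nodal}
Near each nodal separating block, a GH-foliation has a single valued real pluriharmonic first integral, defined outside $D$. Each of its levels is a closed invariant real hypersurface in $\mathbb B\setminus S$, for $\mathbb B$ small enough. Hence no leaf crosses the block.
\end{theorem}

To prove Theorem \ref{main} we do not modify $M$. We view a transverse structure as a foliated disc bundle over $M$, following Haefliger \cite{Hae}, and we look for a holomorphic section. This is a non linear $\dbar$-equation, which we solve along a pencil of parallel lines of $\C^n$. A $\dbar$-method for realizing holonomy was used by P\'erez-Marco and Yoccoz \cite{PY} for a simple singularity in the plane. The proof of Theorem \ref{nodal} rests on the logarithmic model of a GH-foliation, see \cite{CCo}; we prove the version that we need.

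\section{Preliminaries}

Let $f=f_1\cdots f_r$ be a reduced equation of $S$. By a reduction of singularities \cite{Hir} we mean a composition
$$
\pi:(M,K)\to(\C^n,0),\qquad K=\pi^{-1}(0),
$$
of blow-ups with non singular centers, such that $D=\pi^{-1}(S)$ is a normal crossings divisor with non singular components. We require that the first center is the origin and that $\pi$ is an isomorphism outside $Z=\operatorname{Sing}S\cup\{0\}$. Thus $K$ is a connected union of compact components of $D$. All objects on $M$, including the components of $D$, are germs along $K$. We write $f$ for $f\circ\pi$. Since these blow-ups preserve the fundamental group, we have
\begin{equation}\label{H1}
H^1(K,\C)=0,\qquad H^1(K,\C^*)=\{1\}.
\end{equation}

A \emph{residue system} $\lambda$ assigns a complex number $\lambda_E$ to each component $E$ of $D$, in such a way that $\sum_{E\ni q}m_E\lambda_E\neq0$ for every $q\in K$ and every non zero family of integers $m_E\geq0$. A $1$-form with logarithmic poles along $D$ is \emph{adapted} to $\lambda$ if it is integrable and its residue along each $E$ is the constant $\lambda_E$. Two adapted generators of a foliation differ by a unit that equals $1$ on $D$.

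Any foliation on $(M,K)$ comes from a foliation on $(\C^n,0)$, because $Z$ has codimension at least two.

\begin{lemma}\label{adapted}
A germ $\F$ is a GH-foliation with separatrix set $S$ if and only if there is a residue system such that $\pi^*\F$ has an adapted generator near each point of $K$.
\end{lemma}

\begin{proof}
Let $\F$ be such a foliation. A reduction of singularities of $S$ also reduces the singularities of $\F$, see \cite{FM} and \cite[Section 4]{CMR}. That is, at $q\in K$ there are coordinates with $D=(y_1\cdots y_\tau=0)$ and a generator
$$
\sum_{j\leq\tau}b_j\,\frac{dy_j}{y_j}+\sum_{j>\tau}b_j\,dy_j,
$$
where $b_1(q),\dots,b_\tau(q)$ satisfy no non trivial relation with coefficients in $\mathbb Z_{\geq0}$. Integrability gives $b_j\,db_k=b_k\,db_j$ on $y_j=y_k=0$, for $j,k\leq\tau$. Hence the functions $b_j(q)/b_j$ on the hyperplanes $y_j=0$ glue to a function on $D$. Multiplying by an extension of it, we get a generator with constant residues. Two such generators differ by a unit that is locally constant on $D$. By \eqref{H1} we can rescale them so that all these constants are $1$. Their residues then form a residue system.

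Conversely, assume that there are adapted generators. Pull one of them back by a holomorphic map whose image is not in $D$. The residue along each component of the preimage of $D$ is a sum $\sum m_E\lambda_E\neq0$. Applied to curves, this shows that every invariant curve through the origin lies in $S$, so $S$ is the separatrix set. Applied to surfaces, after blowing up so that the map lifts to $M$, it shows that the preimage of $S$ is invariant and contains no saddle node. So $\F$ is a GH-foliation.
\end{proof}

An \emph{equisingular unfolding with constant separatrix set} is a foliation on a neighborhood of $K\times\Delta$ in $M\times\Delta$, where $\Delta$ is a disc, locally generated by integrable logarithmic forms whose restrictions to the slices $M\times\{s\}$ are adapted to $\lambda$.

\section{Transverse Structures}

Fix a residue system $\lambda$. A \emph{local model} on an open set $W\subset M$ is an integrable form
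$$
\Omega=dv+\omega(x,v),\qquad x\in W,\quad |v|<\delta,
$$
where $\omega(\cdot,v)$ is a logarithmic form on $W$, holomorphic in $v$, with constant residues $\lambda_E$. For any holomorphic function $\phi$ with small values, the restriction $d\phi+\omega(x,\phi)$ of $\Omega$ to the graph of $\phi$ is adapted.

\begin{definition}\label{def:ts}
A \emph{transverse structure} $\T$ consists of a finite open cover $\{W_i\}$ of $K$, local models $\Omega_i$ on $W_i$, and holomorphic maps $B_{ij}(x,v)=(x,\beta_{ij}(x,v))$ over $W_i\cap W_j$, such that near $K\times\{0\}$ we have
$$
B_{ij}\circ B_{jk}=B_{ik},\qquad B_{ij}^*\Omega_i\wedge\Omega_j=0,\qquad
\beta_{ij}(x,v)=v\ \text{ for }x\in D.
$$
Thus $\T$ is a germ along $K\times\{0\}$ of foliated disc bundle over $M$. An \emph{isomorphism} is a germ of biholomorphism over the identity of $M$ that fixes $K\times\{0\}$ and conjugates the foliations. A \emph{section} is a family of holomorphic functions $\phi_i$ on $W_i$, defined near $K$ and vanishing on $K$, such that $\phi_i=\beta_{ij}(x,\phi_j)$.
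\end{definition}

The gluing maps need not preserve $v=0$ outside $D$, so there is no obvious section. If a section exists, the restrictions of the $\Omega_i$ to it define a foliation on $(M,K)$. By Lemma \ref{adapted} it comes from a GH-foliation with separatrix set $S$.

\begin{example}\label{ex}
Let $\eta=\sum\lambda_j\,df_j/f_j$, with $\lambda_j\in\C$, and suppose that its residues on $M$ form a residue system. Then $dv+\eta$ is a local model. On an open set where $\eta=c\,dg/g$, with $g$ holomorphic and vanishing exactly on $D$, this model has the first integral $ge^{v/c}$. Any $\theta\in\Diff$ tangent to the identity gives a gluing map there, defined by
$$
g\,e^{\beta/c}=\theta\bigl(g\,e^{v/c}\bigr).
$$
Any cocycle of such maps is a transverse structure. It twists the linear holonomy of $\eta$ by the germs $\theta$.
\end{example}

\begin{lemma}\label{unique}
Let $\Omega,\Omega'$ be local models at $q\in K$ that induce the same foliation on $v=0$. There is a unique germ $B(x,v)=(x,\beta(x,v))$ with $\beta(x,0)=0$ and $B^*\Omega\wedge\Omega'=0$ that is a biholomorphism. Moreover $\beta(x,v)=v$ for $x\in D$.
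\end{lemma}

\begin{proof}
Take $V=y_1\partial/\partial y_1$, where $y_1=0$ is a component of $D$ through $q$. The holomorphic vector field $\widetilde V=V-\omega(V)\,\partial/\partial v$ is tangent to $\Omega$, projects to $V$ and is transverse to $v=0$. Hence $\Psi(x,s)=\exp(s\widetilde V)(x,0)$ is a local biholomorphism. It sends the cylinder over the foliation of $v=0$ to the foliation $\Omega=0$. Define $\Psi'$ in the same way from $\Omega'$, with the same $V$. Then $B=\Psi\circ\Psi'^{-1}$ has the required properties. Any solution must send $\widetilde V'$ to $\widetilde V$, which gives uniqueness. Finally $B^*\Omega=(\partial_v\beta)\,\Omega'$, and comparing residues we get $\partial_v\beta=1$ over $D$.
\end{proof}

\begin{proposition}\label{TF}
Every GH-foliation $\F$ with separatrix set $S$ is induced by a section of a transverse structure $\T(\F)$. Once the residue system is fixed, any transverse structure having a section that induces $\F$ is isomorphic to $\T(\F)$.
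\end{proposition}

\begin{proof}
Let $\omega$ be an adapted local generator and $V$ a logarithmic vector field with $\omega(V)=1$. The pull-back of $\omega$ by $(x,v)\mapsto\exp(vV)(x)$ is a local model inducing $\pi^*\F$ on $v=0$. Lemma \ref{unique} glues these models, and its uniqueness gives the cocycle condition. The section is $\phi_i=0$. For the second statement, replace $v$ by $v-\phi_i(x)$ in each chart and apply Lemma \ref{unique} again.
\end{proof}

We call $\T(\F)$ \emph{the transverse structure of $\F$}.

\section{Existence of Sections}

Theorem \ref{main} is a consequence of the following more precise statement, where $\mathfrak m$ denotes the maximal ideal of $\mathcal O_{\C^n,0}$.

\begin{proposition}\label{sections}
Let $\T$ be a transverse structure. There is a bijection $h\mapsto\phi^h$ from $\mathfrak m$ onto the set of sections of $\T$. If $h$ depends holomorphically on a parameter in a compact disc, so does $\phi^h$.
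\end{proposition}

\subsection{Structure of the proof}
We first replace the gluing conditions by a $\dbar$-equation for one function $v$ on a polydisc of $\C^n$. We solve it on each line parallel to the last axis, with bounds that are uniform even for lines close to $\operatorname{Sing}S$. Then we show that the solution is holomorphic in the other variables.

\subsection{The equation}
Choose linear coordinates $x=(x',x_n)$ with a general $x_n$-axis. Its strict transform meets $K$ at a point $b$ near which $\pi$ is the blow-up of the origin and $D=K$. Say $b\in W_0$. Shrinking the $W_i$ and $\delta$, we assume that the $\beta_{ij}$ are holomorphic near the closures of their domains, and that the cocycle relations hold for $|v|<\delta$ and $x$ close to $K$. Choose smooth functions $\chi_i\geq0$ on $M$, with compact support in $W_i$, such that $\sum\chi_i=1$ near $K$ and $\chi_0=1$ near $b$.

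We work over a small polydisc
$$
P=P'\times\{|x_n|\leq R\},\qquad P'=\{|x'|\leq\varepsilon\}.
$$
The constants denoted by $C$ do not increase when $P$ is shrunk. There is $c>0$ such that, for $R$ small,
\begin{equation}\label{cone}
x\notin S\ \text{ and }\ \chi_0(x)=1\qquad\text{if } |x'|\leq c|x_n|,\quad 0<|x_n|\leq R .
\end{equation}
We take $\varepsilon<cR$. Then $S\cap P$ is finite over $P'$, so the projection $Z'\subset P'$ of $Z$ is a proper analytic subset. We identify
$$
P^*=(P'\setminus Z')\times\{|x_n|\leq R\}
$$
with its preimage in $M$.

Let $d$ be the largest multiplicity of $f$ along a component of $D$. Since $\beta_{ij}-v$ vanishes over $D$, we have
\begin{equation}\label{small}
|\beta_{ij}-v|+|\partial_v\beta_{ij}-1|\leq C|f|^{1/d}.
\end{equation}
For $x\in W_i$, the holomorphic map $v_i\mapsto\sum_j\chi_j(x)\beta_{ji}(x,v_i)$ is therefore close to the identity. If $P$ is small, it has an inverse $\Theta_i(x,v)$ for $|v|<\delta/2$, smooth in $x$ and holomorphic in $v$. The cocycle relations and \eqref{small} give
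$$
\Theta_i=\beta_{ij}(x,\Theta_j),\qquad \sum_j\chi_j\Theta_j=v,\qquad |\Theta_i-v|\leq C|f|^{1/d}.
$$
So a small function $v(x)$ is the same thing as a family of functions $\phi_i=\Theta_i(x,v(x))$ satisfying the gluing conditions. Put
$$
A(x,v)=\sum_j(\Theta_j(x,v)-v)\,\dbar\chi_j=\sum_{k=1}^nA_k(x,v)\,d\bar x_k .
$$
Differentiating $v=\sum\chi_j\phi_j$ and $\phi_j=\beta_{ji}(x,\phi_i)$, we find
\begin{equation}\label{dbar}
\dbar v-A(x,v)=\sum_j\chi_j\,\dbar\phi_j=\Bigl(\sum_j\chi_j\,\partial_v\beta_{ji}\Bigr)\dbar\phi_i .
\end{equation}
The factor in parentheses is close to $1$. Hence the $\phi_i$ are holomorphic in $x_k$ if and only if $\partial v/\partial\bar x_k=A_k(x,v)$.

\subsection{A uniform estimate along lines}
On $P^*$ define
$$
e=\sum_j\left|\frac{\partial\chi_j}{\partial\bar x_n}\right|,\qquad a=|f|^{1/d}e .
$$
We have $|A_n|+|\partial_vA_n|\leq Ca$ for $|v|\leq\delta/4$. By \eqref{cone}, both $a$ and $A$ vanish when $|x_n|\geq|x'|/c$. Denote by $\mu$ the Lebesgue measure of $\C$.

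\begin{lemma}\label{estimate}
There is $\alpha>0$ such that, for all $x'\in P'\setminus Z'$ and $x_n\in\C$,
$$
\int_\C\frac{a(x',\zeta)}{|x_n-\zeta|}\,d\mu(\zeta)\leq C|x'|^\alpha .
$$
\end{lemma}

\begin{proof}
Since $\pi$ is a composition of blow-ups, there is a K\"ahler form $\kappa$ near $K$. Let $L_{x'}\subset M$ be the disc $\{x'\}\times\{|x_n|\leq R\}$. Near $P'\times\{|x_n|=R\}$, which has the homotopy type of a circle, we can write $\kappa=d\vartheta$. By Stokes' theorem,
$$
\int_{L_{x'}}\kappa-\int_{\partial L_{x'}}\vartheta
$$
is constant on the connected set $P'\setminus Z'$. So the areas of the $L_{x'}$ are bounded. The $\chi_j$ are smooth on $M$, hence $\int e(x',\zeta)^2\,d\mu\leq C$.

The Jacobian of $\pi$ vanishes only on $D$, so $e\leq C|f|^{-N}$ for some $N$. Choose $p>2$ with $N(p-2)\leq p/d$. Then $a^p=|f|^{p/d}e^{p-2}e^2\leq Ce^2$. Thus $a(x',\cdot)$ is bounded in $L^p$, and it is supported in a disc of radius $|x'|/c$. H\"older's inequality gives the lemma with $\alpha=1-2/p$.
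\end{proof}

\subsection{Solving the equation}
Consider the Cauchy transform in the last variable,
$$
Tg(x)=\frac1\pi\int_\C\frac{g(x',\zeta)}{x_n-\zeta}\,d\mu(\zeta).
$$
Given $h\in\mathfrak m$, shrink $P$ so that $|h|\leq\delta/8$, and consider on each disc $L_{x'}$ the equation
\begin{equation}\label{fixed}
v=h+T\bigl(A_n(\cdot,v)\bigr).
\end{equation}
By Lemma \ref{estimate}, if $\varepsilon$ is small, the right hand side is a contraction of the set of continuous functions with $\sup|v|\leq\delta/4$. So there is a unique solution, and
\begin{equation}\label{near}
|v-h|\leq C|x'|^\alpha .
\end{equation}
The form $A$ is smooth over $P^*$. The implicit function theorem and the H\"older estimates for $T$ then show that $v$ is smooth in the interior of $P^*$. By \eqref{dbar}, the functions $\phi_i=\Theta_i(x,v)$ are holomorphic in $x_n$.

\begin{lemma}
The $\phi_i$ are holomorphic in all the variables.
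\end{lemma}

\begin{proof}
Fix $k<n$ and $x'\notin Z'$. The functions $s_i=\partial\phi_i/\partial\bar x_k$ are holomorphic in $x_n$ and satisfy $s_j=(\partial_v\beta_{ji})\,s_i$. Put $w=\sum\chi_js_j$. By \eqref{small} we have $|s_j-w|\leq C|f|^{1/d}|w|$, and therefore
$$
\left|\frac{\partial w}{\partial\bar x_n}\right|
=\left|\sum_j(s_j-w)\frac{\partial\chi_j}{\partial\bar x_n}\right|\leq Ca\,|w| .
$$
For $|x_n|>|x'|/c$ we have $w=\partial v/\partial\bar x_k$. Since $h$ is holomorphic, \eqref{fixed} shows that $w$ coincides there with the Cauchy transform of a function supported in $|x_n|\leq|x'|/c$. So $w$ extends to the whole line and tends to $0$ at infinity. By Liouville's theorem $w=T(\partial w/\partial\bar x_n)$. Lemma \ref{estimate} gives $\sup|w|\leq C\varepsilon^\alpha\sup|w|$. Hence $w=0$ if $\varepsilon$ is small, and all the $s_j$ vanish.
\end{proof}

Each $\phi_i$ is bounded and holomorphic outside a proper analytic subset, so it extends holomorphically to $W_i$ near $K$. By \eqref{near}, $v$ tends to $0$ at the origin, so $\phi_i$ vanishes on $K$. This defines the section $\phi^h$. It depends holomorphically on parameters, because the iterates converging to the solution of \eqref{fixed} do.

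Conversely, let $(\phi_i)$ be a section. Put $v=\sum\chi_j\phi_j$ and $h=v-T(A_n(\cdot,v))$. By \eqref{dbar}, $h$ is holomorphic in $x_n$. Near the circle $|x_n|=R$ we have $v=\phi_0$, and $v-h$ extends holomorphically to the exterior and vanishes at infinity. So $h$ is the Cauchy integral of $\phi_0$ on this circle, and it is holomorphic inside $P$. Lemma \ref{estimate} gives $h(0)=0$. By the uniqueness in \eqref{fixed} we have $\phi=\phi^h$, and $h$ is determined by $\phi$. This proves Proposition \ref{sections}.

\subsection{End of the proof of Theorem \ref{main}}
The section $\phi^0$ induces a GH-foliation $\F$ with separatrix set $S$, and $\T\cong\T(\F)$ by Proposition \ref{TF}. This proves (1).

If $\T(\F_0)\cong\T(\F_1)$, then $\F_0$ and $\F_1$ are induced by two sections $\phi^{h_0}$, $\phi^{h_1}$ of the same structure. Put $h_s=(1-s)h_0+sh_1$, with $s$ in a disc $\Delta$ containing $[0,1]$. The pull-backs of the $\Omega_i$ by $(x,s)\mapsto(x,\phi_i^{h_s}(x))$ define the required unfolding.

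Locally it is given by $\omega_s+g\,ds$. Choose a logarithmic vector field $V$ with $\omega_s(V)=1$. Then $\partial/\partial s-gV$ is tangent to the unfolding and to each component of $D\times\Delta$, hence to $K\times\Delta$. Patch these fields by a partition of unity and integrate the associated real field from $s=0$ to $s=1$. We obtain a germ of diffeomorphism of $(M,K)$ that sends $\pi^*\F_0$ to $\pi^*\F_1$. It is transversely holomorphic, because the flow moves points inside the leaves of the unfolding. \qed

\section{Prescribed Monodromy}

We prove Theorem \ref{mono}. The form $\eta=du/u$ has positive residues on $M$. Regard $u$ as a function on the universal cover of $\mathbb B\setminus S$, so that $u\circ\gamma=\rho_0(\gamma)u$, where $\rho_0$ is the linear part of $\rho$. Note that $|\rho_0(\gamma)|=1$, and that $|u|$ is single valued and tends to $0$ along $D$.

Cover $K$ by small polydiscs $W_i$. Choose a component $\widetilde W_i$ of the preimage of $W_i\setminus D$, with stabilizer $\Pi_i$. By hypothesis there is a germ $\theta_i$, tangent to the identity, such that $\rho(\gamma)\circ\theta_i=\theta_i\circ\rho_0(\gamma)$ for $\gamma\in\Pi_i$. Take $\Omega_i=dv+\eta$. Given $x\in(W_i\cap W_j)\setminus D$, choose lifts $\tilde x\in\widetilde W_j$ and $\gamma\tilde x\in\widetilde W_i$, and define $\beta_{ij}$, close to $v$, by
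$$
\theta_i\bigl(u(\gamma\tilde x)\,e^{\beta_{ij}}\bigr)=\rho(\gamma)\circ\theta_j\bigl(u(\tilde x)\,e^{v}\bigr).
$$
Changing the lifts does not change $\beta_{ij}$. On each component of $W_i\cap W_j$ it is given by one germ tangent to the identity, up to conjugation by rotations. Hence $\beta_{ij}=v+O(|u|)$, and it extends holomorphically with $\beta_{ij}=v$ over $D$. The cocycle relations hold because $\rho$ is a representation.

Proposition \ref{sections} gives a section $(\phi_i)$. The functions $\tilde u=\theta_i(ue^{\phi_i})$ on the $\widetilde W_i$ are first integrals of the induced foliation, and $\tilde u/u\to1$ at the origin. On the overlaps they satisfy $\tilde u\circ\gamma=\rho(\gamma)\circ\tilde u$, which is the meaning of ``monodromy $\rho$''. \qed

\section{Monodromy Concentrated at the Origin}

This section contains the proof of Theorem \ref{exotic}.

\subsection{The construction}
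Let $\ell_1,\dots,\ell_m$ be linear forms on $\C^3$, any three of them independent. Put
$$
g_i=\prod_{j\neq i}\ell_j,\qquad f=\prod_{i=1}^m\ell_i(\ell_i+g_i),\qquad t_i=\frac{g_i}{\ell_i},\qquad c_{ij}=\prod_{k\neq i,j}\ell_k .
$$
The $2m$ components of $S=(f=0)$ are non singular. Since $g_i=c_{ij}\ell_j$, they meet only along the lines $\Gamma_{ij}=(\ell_i=\ell_j=0)$.

On $M$, the functions $\ell_i$, $g_i$ and $\ell_i+g_i$ are locally monomials times units. So one of $\ell_i$, $g_i$ divides the other at each point \cite[Lemma 4.7]{BM}, and $t_i$ is a holomorphic map $M\to\mathbb P^1$. The function $t_it_j=c_{ij}^2$ vanishes on $K$. Hence the open sets
$$
W_i=\{|t_i|>1/3\},\qquad i=1,\dots,m,
$$
are pairwise disjoint near $K$. Together with $W_0=\{|t_i|<1/2\text{ for all }i\}$ they cover $K$, with no triple overlaps. On $W_0$ the function $f$ has the holomorphic square root
$$
u=\ell_1\cdots\ell_m\prod_i(1+t_i)^{1/2}.
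$$

Define $\theta_i$ by $\theta_i^{-1}(z)=(z-\sigma_i(z))/2$. It is tangent to the identity, and $\sigma_i\circ\theta_i(z)=\theta_i(-z)$. As in Example \ref{ex}, take the model $dv+df/(2f)$ on every open set and glue by
$$
ue^{v_0}=\theta_i(ue^{v_i})\quad\text{on }W_0\cap W_i .
$$
Let $(\phi_i)$ be a section and $\F$ the induced GH-foliation. It has the first integral $\tilde u=ue^{\phi_0}$ on $W_0$ and the two valued first integral $u_i=f^{1/2}e^{\phi_i}$ on $W_i$. They are related by $\tilde u=\theta_i(u_i)$.

Continuing $\tilde u$ along a path that enters $W_i$ and returns to $W_0$, we get $\tilde u$ or $\sigma_i\circ\tilde u$. The second case occurs for a path that turns once around $\ell_i=0$ or once around $\ell_i+g_i=0$. This proves (1).

The foliation is non singular outside $\operatorname{Sing}S=\bigcup\Gamma_{ij}$. Blow up $\Gamma_{ij}$ away from the origin, and let $L_q\cong\mathbb P^1$ be the fiber over $q\in\Gamma_{ij}\setminus\{0\}$, with coordinate $s=\ell_i/\ell_j$. Writing $c=c_{ij}(q)$, we have on $L_q$
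$$
t_i=c/s,\qquad t_j=cs,\qquad t_k=0\quad(k\neq i,j).
$$
The strict transform of $S$ meets $L_q$ transversally at four points. The points $s=0,-c$ lie in $W_i$ and have monodromy $\sigma_i$. The points $s=\infty,-1/c$ lie in $W_j$ and have monodromy $\sigma_j$. This proves (2).

From now on we assume that $G$ is not solvable. Its subgroup of germs tangent to the identity is then not abelian. A commutator is tangent to the identity at a higher order than its factors, so $G$ contains germs $z+az^{k+1}+\cdots$, $a\neq0$, with two different values of $k\geq1$.

\subsection{Projective structures}
We use a standard argument, see \cite{Tou}. Suppose that $\F$ has a transversely projective structure, with poles allowed. The Schwarzian derivative of the developing map with respect to a local first integral is a meromorphic first integral.

At a general point of $\ell_i=0$, the first integral $u_i^2$ is a submersion. So the structure is given there by a meromorphic projective structure on the $u_i^2$-line. Equivalently, it is given on the $\tilde u$-line by a meromorphic Schwarzian $Q_i(\tilde u)$ defining a $\sigma_i$-invariant structure. Continuing analytically to $W_0$, we see that all the $Q_i$ are one and the same germ $Q$. Thus
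$$
Q(g(z))\,g'(z)^2+\{g,z\}=Q(z)\qquad\text{for all }g\in G,
$$
where $\{g,z\}$ is the Schwarzian derivative. Take $g=z+az^{k+1}+\cdots$ and compare the terms of lowest order. If $Q$ has a pole of order $\nu>2$, we get $\nu=2k+2$. Otherwise we get $k^2=1-2Q_{-2}$, where $Q_{-2}$ is the coefficient of $z^{-2}$. In both cases $Q$ determines $k$, a contradiction.

\subsection{Pull-backs from a surface}
We may assume $\sigma_1\neq\sigma_2$, so that $\langle\sigma_1,\sigma_2\rangle$ is infinite dihedral. Let $E$ be the exceptional divisor over $\Gamma_{12}\setminus\{0\}$, with fibers $L_q$. Let $X_q$ be the elliptic curve that doubly covers $L_q$ with branch points $0,-c,\infty,-1/c$. Their cross ratio $c^2$ is not constant in $q$.

On $X_q$ the monodromy of $\tilde u$ takes values in $\langle\sigma_1\sigma_2\rangle\cong\mathbb Z$ and is trivial around the ramification points. It defines a non zero class $\xi_q\in H^1(X_q,\mathbb Z)$. Since $\tilde u$ vanishes to order two along $E$, the holonomy group $G_q$ of $E$ along $L_q$ maps onto $\langle\sigma_1,\sigma_2\rangle$ with a kernel of order at most two.

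Suppose that $\F=F^*\mathcal G$, where $F$ is a meromorphic map of generic rank two to a non singular surface $\Sigma$. If $F$ contracts $E$ to a point, we blow up that point. The order along $E$ of the pull-back of a local volume form decreases, and it is non negative. So after finitely many steps $F|_E$ is not constant. As $E$ is invariant, its general points are sent to one leaf $\mathcal L$ of $\mathcal G$.

For a general $q$, remove from $L_q$ a finite set containing the four branch points, so that $F$ is holomorphic near the remaining set $L_q^\circ$ and sends it into $\mathcal L$. On transversals, $F$ induces a non constant germ $\Phi$ such that
$$
\operatorname{hol}_{\mathcal G}(F\gamma)\circ\Phi=\Phi\circ\operatorname{hol}_{\F}(\gamma),\qquad\gamma\in\pi_1(L_q^\circ).
$$
This gives a homomorphism with finite kernel from $G_q$ to the holonomy group $G_{\mathcal L}$ of $\mathcal L$. Since $G_q$ is infinite, $F|_{L_q}$ is not constant. So $\mathcal L$ is a compact curve minus a finite set, and the image of $G_q$ has finite index in $G_{\mathcal L}$.

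Hence $G_{\mathcal L}$ has an infinite cyclic subgroup of finite index. Fix one. It determines a finite cover $Y^\circ\to\mathcal L$, with smooth compactification $Y$, and a non zero class $\xi\in H^1(Y^\circ,\mathbb Z)$. Neither depends on $q$.

Take a finite cover $\widetilde L$ of $L_q$ that dominates $X_q$ and $Y$ and on which the holonomy group is infinite cyclic. The pull-backs of $\xi_q$ and $\xi$ are non zero and factor through this cyclic group, so they are proportional. In particular $\xi$ vanishes on the loops around the punctures, and $\xi\in H^1(Y,\mathbb Z)$. Thus the Hodge substructures $H^1(X_q,\mathbb Q)$ and $H^1(Y,\mathbb Q)$ of $H^1(\widetilde L,\mathbb Q)$ have non zero intersection. The first one is simple, so $X_q$ is isogenous to a factor of the Jacobian of $Y$. Only countably many elliptic curves have this property, whereas the modulus of $X_q$ varies. This contradiction proves (3). \qed

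\section{Nodal Separating Blocks}

Let $\F$ be a GH-foliation with separatrix set $S$ and residue system $\lambda$. Denote by $\lambda_j$ the residue along the strict transform of $f_j=0$, and put $\eta=\sum\lambda_j\,df_j/f_j$.

\subsection{The logarithmic model}

\begin{lemma}\label{model}
If $\omega$ is an adapted local generator of $\pi^*\F$, then $\omega-\eta$ is holomorphic and its pull-back to each component of $K$ is zero.
\end{lemma}

\begin{proof}
Take adapted generators $\omega_i$ on a cover of $K$, with $\omega$ among them. They differ by units equal to $1$ on $D$. Hence $\omega_i-\omega_j$ is holomorphic and its pull-back to each component of $D$ is zero.

Let $\delta_E$ be the residue of $\omega_i-\eta$ along $E$. It vanishes unless $E$ is exceptional. If $y_{E,i}$ are local equations, the forms
$$
\omega_i-\eta-\sum_E\delta_E\,dy_{E,i}/y_{E,i}
$$
are holomorphic. Restricting them to the normalization of a curve $\Gamma\subset K$, we see that $\sum\delta_E\,c_1(E)$ vanishes in $H^1(\Gamma,\Omega^1_\Gamma)$. So $\sum\delta_E\,E\cdot\Gamma=0$ for every such curve. The negativity lemma \cite[Lemma 3.39]{KM}, applied to the real and imaginary parts, gives $\delta_E=0$.

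The forms $\omega_i-\eta$ now induce a holomorphic form on each component of $K$, and these agree on the intersections. They are closed, since the components are projective. By \eqref{H1} they have a common continuous primitive on $K$. It is holomorphic on each compact component, hence constant.
\end{proof}

\subsection{Proof of Theorem \ref{nodal}}
A point of $K$ is \emph{nodal} if the ratios of the residues at it are real and not all positive. A \emph{nodal separating block} $\mathcal B$ is a connected component of the union of the intersections $E\cap E'$ with $\lambda_E/\lambda_{E'}<0$, such that all its points are nodal \cite{CMR}. The set $\mathcal B_0=\mathcal B\cap K$ is compact and connected. We rescale $\lambda$ so that $\lambda_E$ is real for every $E$ that meets $\mathcal B_0$.

Nodal points are linearizable, see \cite{CM} and \cite[Section 4.1]{CMR}. So at each point of $\mathcal B_0$ there is an adapted generator $\sum\lambda_E\,dy_E/y_E$. It is the only closed one, because a nodal singularity has no non constant holomorphic first integral. These generators glue to a closed form $\omega_{\mathcal B}$ on a neighborhood $W$ of $\mathcal B_0$. By Lemma \ref{model}, the local primitives of $\omega_{\mathcal B}-\eta$ are locally constant on $K$. Those that vanish on $K$ glue, so $\omega_{\mathcal B}-\eta$ is exact after shrinking $W$.

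Next, we have
$$
\operatorname{Re}\eta=d\Bigl(\sum_j\operatorname{Re}\lambda_j\,\log|f_j|\Bigr)-\sum_j\operatorname{Im}\lambda_j\;d\arg f_j .
$$
The vector $(\operatorname{Im}\lambda_j)$ solves the rational linear system $\sum_jk_j\operatorname{ord}_E(f_j)=0$, where $E$ runs over the components that meet $\mathcal B_0$. So it is a real combination of integer solutions. For an integer solution, $\prod f_j^{k_j}$ is a holomorphic unit near $\mathcal B_0$. It is constant on the compact connected analytic set $\mathcal B_0$, so its argument is single valued nearby. Hence, shrinking $W$ again,
$$
\operatorname{Re}\omega_{\mathcal B}=dH,
$$
with $H$ single valued on $W\setminus D$. This is the required first integral. Locally it is $\sum\lambda_E\log|y_E|$ plus a constant.

At a point of $(W\cap K)\setminus\mathcal B_0$ all the residues have the same sign, if $W$ is small, so $H$ tends to $+\infty$ or to $-\infty$ there. Thus the closure of a level of $H$ meets $W\cap K$ only in $\mathcal B_0$. Take a neighborhood $W'$ of $\mathcal B_0$, relatively compact in $W$. Over a small enough ball $\mathbb B$, the level stays away from $\partial W'$. Its part in $W'$ is therefore a closed invariant hypersurface of $\mathbb B\setminus S$, and no leaf can pass through it. \qed

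\end{document}
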